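\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{q}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\renewcommand{\phi}{\varphi}
\renewcommand{\d}{{\rm d}}
\newcommand{\dhat}{\widehat{\rm d}}
\newcommand{\e}{\varepsilon}
\newcommand{\h}{\hookrightarrow_h}
\newcommand{\B}{\mathcal B}

\begin{document}

\title{Acylindrically hyperbolic groups act properly with strongly contracting elements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A group that acts properly on a proper geodesic space with a strongly contracting element is virtually cyclic or acylindrically hyperbolic. We prove the converse: every countable acylindrically hyperbolic group has a free, statistically convex-cocompact action on a graph of bounded valence in which any prescribed generalized loxodromic element is strongly contracting. The proof uses a proper version of the Abbott--Hume--Osin action induced from a hyperbolically embedded subgroup. We also give a finitely presented example showing that the action cannot in general be made cocompact.
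\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{1.1. Strong contraction and acylindrical hyperbolicity.}
Throughout, groups act by isometries. An action of $G$ on $S$ is \emph{proper} if $\{g\in G\mid \d_S(o,go)\le r\}$ is finite for all $o\in S$ and $r\ge 0$.

\begin{defn}
Let $Z$ be a subset of a geodesic space $S$ such that every point of $S$ has a nearest point in $Z$. The set $Z$ is \emph{strongly contracting} if there is a constant $C$ with the following property: if $\d_S(s,t)\le \d_S(s,Z)$ and $s^*,t^*$ are points of $Z$ nearest to $s,t$, respectively, then $\d_S(s^*,t^*)\le C$. An isometry $g$ of $S$ is \emph{strongly contracting} if, for some $o\in S$, the map $n\mapsto g^no$ is a quasi-isometric embedding of $\mathbb Z$ with strongly contracting image.
\end{defn}

Proper actions with a strongly contracting element are the standard setting for orbit counting and ergodic theory beyond hyperbolic spaces. Growth tightness \cite{ACT}, purely exponential growth \cite{Yang}, counting of conjugacy classes \cite{GY}, and Patterson--Sullivan theory \cite{CouPS} have all been developed in this framework. The sharpest results also require the action to be \emph{statistically convex-cocompact}; this weak form of cocompactness is recalled in Section 2.1.

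\begin{ex}
\begin{enumerate}
\item[(a)] Loxodromic isometries of hyperbolic spaces and rank one isometries of proper CAT(0) spaces are strongly contracting; see \cite{ACT}.
\item[(b)] Pseudo-Anosov mapping classes are strongly contracting in Teichm\"uller space \cite{Min}.
\item[(c)] Hierarchically hyperbolic groups act properly and coboundedly on injective metric spaces \cite{HHP}, and their Morse elements are strongly contracting there \cite{SZ}.
\end{enumerate}
\end{ex}

A group is \emph{acylindrically hyperbolic} if it has a non-elementary acylindrical action on a hyperbolic space \cite{Osi}. By the work of Bestvina, Bromberg, and Fujiwara \cite{BBF} and Sisto \cite{Sis}, a group acting properly on a proper geodesic space with a strongly contracting element is virtually cyclic or acylindrically hyperbolic. This paper is about the converse.

\begin{q}\label{Q}
Does every countable acylindrically hyperbolic group act properly on a proper geodesic space with a strongly contracting element? If the group is finitely generated, can the action be chosen cocompact?
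\end{q}

To the best of our knowledge, both parts have been open. The two classes of groups are compared in \cite[Section 1]{Yang}. The known constructions use additional geometry, as in the examples above, whereas an acylindrical action is usually far from proper. Recent counting theorems for general acylindrically hyperbolic groups are proved without any contraction in the counting metric; see Ding and Yang \cite{DY}, who point out in Section 1.4 of that paper that even weak contraction is not known to hold in Cayley graphs of such groups.

We answer the first part affirmatively, for each element separately. An element of $G$ is \emph{generalized loxodromic} if it is loxodromic for some acylindrical action of $G$ on a hyperbolic space.

\begin{thm}\label{main1}
Let $G$ be a countable group that is not virtually cyclic. For every $g\in G$, the following conditions are equivalent.
\begin{enumerate}
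\item[(a)] The element $g$ is generalized loxodromic.
\item[(b)] The element $g$ is strongly contracting for some proper action of $G$ on a proper geodesic space.
\item[(c)] The element $g$ is strongly contracting for some free, statistically convex-cocompact action of $G$ on a connected graph of bounded valence.
\end{enumerate}
In particular, $G$ is acylindrically hyperbolic if and only if it acts properly on a proper geodesic space with a strongly contracting element.
\end{thm}

Countability is necessary for a proper action to exist. The theorem applies, for instance, to fully irreducible elements of $Out(F_n)$. These are strongly contracting for the Lipschitz metric on Outer space \cite{AK}, but that metric is not symmetric.

Because of condition (c), the theory of statistically convex-cocompact actions applies to all countable acylindrically hyperbolic groups. As a sample, we record what follows from Theorems B and C of \cite{Yang} and the corollary to the latter.

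\begin{cor}
Every countable acylindrically hyperbolic group $G$ acts freely on a connected graph $S$ of bounded valence so that orbits have purely exponential growth and, for every infinite $N\lhd G$, the growth rate of $G/N$ acting on $S/N$ is strictly less than that of $G$ acting on $S$.
\end{cor}

For finitely generated groups, the second property was proved for the action on any Cayley graph in \cite{DY}.

The second part of Question \ref{Q} has a negative answer, even if strong contraction is replaced by weak contraction (see Section 2.1).

\begin{thm}\label{main2}
The group
$$
G=\langle a,b,t,x\mid b^{-1}ab=a^2,\ [a,t]=[b,t]=1,\ t^{-1}xt=xa\rangle
$$
is acylindrically hyperbolic. If $G$ acts on a geodesic space and the orbit map is a quasi-isometric embedding, then no element of $G$ is weakly contracting. In particular, no proper cobounded action of $G$ on a geodesic space has a strongly contracting element.
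\end{thm}

\paragraph{1.2. Proper induced actions.}
Our starting point is a construction of Abbott, Hume, and Osin \cite{AHO}. Let $H$ be hyperbolically embedded in $G$ with respect to $X\subseteq G$, and let $H$ act on a graph $R$. They extend this action to $G$ by placing a copy of $R$ at every coset of $H$ and joining the copies by edges labeled by $X$. The graph $R$ is undistorted in the resulting space because the nearest point projection $G\to H$, taken in the relative Cayley graph, is a Lipschitz retraction for the new metric.

This action is not proper when $X$ is infinite, and $X$ can be taken finite only in the relatively hyperbolic case. We change the way the copies of $R$ are joined and obtain the following.

\begin{thm}\label{main3}
Let $H$ be a hyperbolically embedded subgroup of a countable group $G$. Suppose that $H$ acts on a connected graph $R$ with trivial vertex stabilizers. Then this action extends to an action of $G$ with trivial vertex stabilizers on a connected graph $S\supseteq R$ such that the following hold.
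\begin{enumerate}
\item[(a)] The subgraph $R$ is convex and strongly contracting in $S$.
\item[(b)] If $R$ is locally finite, or has bounded valence, then the same is true of $S$. If $H$ acts freely on $R$, then $G$ acts freely on $S$.
\item[(c)] If $H$ is infinite, $H\ne G$, and $R$ is the Cayley graph of $H$ with respect to a finite generating set, then the action of $G$ on $S$ is statistically convex-cocompact.
\end{enumerate}
\end{thm}

Properness alone can be achieved by assigning lengths tending to infinity to the edges labeled by $X$. The difficulty is that a geodesic may then run alongside $R$ without approaching it. Our observation is that a path which makes enough progress along a coset \emph{determines} that coset, and the projection of its own origin to it, up to boundedly many choices. We therefore let the length of an edge be proportional to the length of a description of its label in a suitable language. An edge that jumps directly to the coset is then no more expensive than the path, up to an additive constant, and this forces geodesics to enter $R$. Since there are only exponentially many descriptions of a given length, the valence can be kept bounded.

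Measuring objects by the length of self-delimiting descriptions is the basic idea of prefix Kolmogorov complexity \cite{LV}, although no computability is involved here. The estimates for projections in Section 3.1 are modeled on the theory of projection complexes \cite{BBF,BBFS}, which Balasubramanya \cite{Bal} applied to hyperbolically embedded subgroups. We prove the versions that we need directly.

\section{Preliminaries}

\subsection{Contraction and growth: notation and terminology}

Graphs may have loops and multiple edges, and every edge has length $1$. A Cayley graph has one edge for each pair consisting of a group element and a generator, so the group acts on it freely. An action with trivial vertex stabilizers on a connected locally finite graph is proper. The length of a path $p$ is denoted by $\ell(p)$. A subgraph is \emph{convex} if it contains every geodesic whose endpoints it contains.

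In a proper geodesic space, a closed set at finite Hausdorff distance from a strongly contracting set is strongly contracting \cite{ACT,Yang}.

We call $Z\subseteq S$ \emph{weakly contracting} if there are constants $\alpha,C>0$ and a map $\pi\colon S\to Z$ such that
\begin{enumerate}
\item[--] for every $r$, the function $s\mapsto \d_S(s,\pi(s))$ is bounded on the $r$-neighborhood of $Z$;
\item[--] $\d_S(\pi(s),\pi(t))\le C$ whenever $\d_S(s,t)\le\alpha\,\d_S(s,Z)$.
\end{enumerate}
The first condition holds for nearest point projections and for coarsely Lipschitz retractions. In particular, strongly contracting sets are weakly contracting. An isometry $g$ is \emph{weakly contracting} if some map $n\mapsto g^no$ is a quasi-isometric embedding with weakly contracting image.

Let $G$ act properly on a proper geodesic space $S$, and let $o\in S$. The \emph{growth rate} of a subset $E\subseteq G$ is
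$$
\omega(E)=\limsup_{r\to\infty}\frac1r\log|\{g\in E\mid \d_S(o,go)\le r\}|.
$$

\begin{defn}[\cite{Yang}, following \cite{ACT}]
For $0<M_1\le M_2$, let $\mathcal O_{M_1,M_2}$ be the set of $g\in G$ for which some geodesic between the balls $B(o,M_2)$ and $B(go,M_2)$ has its interior outside the $M_1$-neighborhood of $Go$. The action is \emph{statistically convex-cocompact} if $\omega(\mathcal O_{M_1,M_2})<\omega(G)$ for some $M_1,M_2$.
\end{defn}

\subsection{Hyperbolically embedded subgroups}

Let $H\le G$, and let $X$ be a symmetric subset of $G$ such that $X\cup H$ generates $G$. Let $\Gamma$ be the Cayley graph of $G$ over the disjoint union $X\sqcup H$. By a \emph{coset} we always mean a left coset of $H$. For a coset $A$, an \emph{$A$-edge} is an edge of $\Gamma$ that has its endpoints in $A$ and is labeled by a letter from $H$. Cosets have diameter at most $1$ in $\Gamma$, so a geodesic contains at most one $A$-edge for each $A$.

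For $a,b\in A$, let $\dhat(a,b)\in[0,\infty]$ be the infimum of the lengths of paths in $\Gamma$ from $a$ to $b$ that contain no $A$-edges. This defines a $G$-invariant family of extended metrics on the cosets.

\begin{defn}[\cite{DGO}]
The subgroup $H$ is \emph{hyperbolically embedded} in $G$ with respect to $X$, written $H\h(G,X)$, if $\Gamma$ is hyperbolic and every ball of finite radius in $(H,\dhat)$ is finite. It is \emph{hyperbolically embedded} if this holds for some $X$.
\end{defn}

We use two properties of hyperbolic embeddings. The first is a special case of the bound on isolated components of geodesic polygons \cite[Proposition 4.14]{DGO}; see also \cite[Section 2.3]{AHO}. The second is \cite[Lemma 4.11]{DGO} applied to the strongly bounded presentation with linear relative isoperimetric function given by \cite[Theorem 4.24]{DGO}.

\begin{lem}\label{DGO}
Suppose that $H\h(G,X)$. There are an integer $D\ge1$ and a finite symmetric set $\Omega\subseteq H$ with the following properties.
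\begin{enumerate}
\item[(a)] Suppose that one side of a (possibly degenerate) geodesic quadrilateral in $\Gamma$ is an $A$-edge with endpoints $a,b$, and the other sides contain no $A$-edges. Then $\dhat(a,b)\le 4D$.
\item[(b)] Every $h\in H$ with $\dhat(1,h)<\infty$ is a product of at most $D\,\dhat(1,h)$ elements of $\Omega$.
\end{enumerate}
\end{lem}

Part (a) of the next proposition is \cite[Theorem 1.4]{Osi}. Part (b) is proved in \cite{Sis}; see also \cite{BBF} and \cite[Section 1.4]{ACT}.

\begin{prop}\label{known}
Let $g$ be an element of infinite order in a group $G$.
\begin{enumerate}
\item[(a)] The element $g$ is generalized loxodromic if and only if it belongs to a virtually cyclic hyperbolically embedded subgroup of $G$.
\item[(b)] If $g$ is strongly contracting for a proper action of $G$ on a proper geodesic space, then it belongs to such a subgroup.
\end{enumerate}
\end{prop}

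\section{Projections, programs, and the induced action}

From here to the end of the proof of Theorem \ref{main3}, $G$ is countable, $H\h(G,X)$, and $D,\Omega$ are given by Lemma \ref{DGO}. We put $\theta=4D$.

\subsection{Nearest point projections to cosets}

For $x\in G$ and a coset $A$, let $P_A(x)$ be the set of \emph{all} points of $A$ nearest to $x$ in $\Gamma$. For a coset $B\ne A$, let $P_A(B)$ be the set of all points of $A$ nearest to $B$. Let $\d_A(x,y)\in[0,\infty]$ be the diameter of $P_A(x)\cup P_A(y)$ with respect to $\dhat$. The function $\d_A$ is symmetric, satisfies the triangle inequality, and agrees with $\dhat$ on $A$. All these definitions are $G$-equivariant.

Part (b) of the next lemma is a form of the strong Behrstock inequality of \cite{BBFS}.

\begin{lem}\label{proj}
\begin{enumerate}
\item[(a)] If some geodesic from $x$ to $y$ in $\Gamma$ contains no $A$-edge, then $\d_A(x,y)\le\theta$. In particular, this holds if $x=y$, if $x^{-1}y\in X$, or if $xH=yH\ne A$.
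\item[(b)] Let $A\ne B$ be cosets. If $\d_B(x,a)>2\theta$ for some $a\in A$, then $P_A(x)=P_A(B)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $a\in P_A(x)$ and $b\in P_A(y)$ be distinct. Geodesics $[x,a]$ and $[y,b]$ meet $A$ only at $a$ and $b$, so they contain no $A$-edges. Lemma \ref{DGO} (a) gives $\dhat(a,b)\le\theta$. The same argument with a trivial geodesic bounds the diameters of $P_A(x)$ and $P_A(y)$.

(b) For every $a'\in A$, we have $\d_B(a,a')\le\theta$ and hence $\d_B(x,a')>\theta$. By (a), every geodesic from $x$ to $a'$ contains a $B$-edge. Therefore
$$
\d_\Gamma(x,a')=\d_\Gamma(x,B)+1+\d_\Gamma(B,a').
$$
Minimizing over $a'\in A$ gives the claim.
\end{proof}

Fix a geodesic $p$ from $x$ to $y$. If $\d_A(x,y)>6\theta$, then $p$ contains exactly one $A$-edge. Thus there are finitely many such cosets. Written in the order in which their edges occur on $p$, they form a \emph{list of large cosets} for $(x,y)$.

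\begin{lem}\label{order}
Let $A_1,\ldots,A_m$ be a list of large cosets for $(x,y)$, and let $z\in G$. If $\d_{A_i}(x,z)>3\theta$, then $P_{A_j}(z)=P_{A_j}(y)$ for all $j<i$. If $\d_{A_i}(z,y)>3\theta$, then $P_{A_j}(z)=P_{A_j}(x)$ for all $j>i$.
\end{lem}

\begin{proof}
By symmetry, it suffices to prove the first claim. Let $j<i$, and let $a$ be an endpoint of the $A_j$-edge of $p$. The part of $p$ from $x$ to $a$ has no $A_i$-edge, so $\d_{A_i}(x,a)\le\theta$. Hence both $\d_{A_i}(z,a)$ and $\d_{A_i}(y,a)$ exceed $2\theta$. By Lemma \ref{proj} (b), $P_{A_j}(z)=P_{A_j}(A_i)=P_{A_j}(y)$.
\end{proof}

For a coset $A$ and a set of cosets $\B$, define
$$
\nu_A(x,y)=\max\{0,\d_A(x,y)-6\theta\},\qquad \nu_\B(x,y)=\sum_{A\in\B}\nu_A(x,y).
$$
We write $\nu$ for $\nu_\B$ when $\B$ is the set of all cosets.

\begin{lem}\label{tri}
For all $\B$ and all $x,y,z\in G$, we have $\nu_\B(x,y)\le\nu_\B(x,z)+\nu_\B(z,y)+12\theta$.
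\end{lem}

\begin{proof}
Only the large cosets $A_1,\ldots,A_m$ for $(x,y)$ contribute to the left side. Let $i$ be the largest index with $\d_{A_i}(x,z)>3\theta$, or $i=0$ if there is none. If $i<m$, then $\d_{A_{i+1}}(z,y)>3\theta$. By Lemma \ref{order}, $\nu_{A_j}(x,y)=\nu_{A_j}(x,z)$ for $j<i$, and $\nu_{A_j}(x,y)=\nu_{A_j}(z,y)$ for $j>i+1$. For each of the at most two remaining cosets $A$, the triangle inequality gives $\nu_A(x,y)\le\nu_A(x,z)+\nu_A(z,y)+6\theta$.
\end{proof}

We replace $X$ by the set
$$
Y=\{y\in G\mid \nu(1,y)\le4\theta\}.
$$
It is symmetric and contains $X\cup\{1\}$. If $z^{-1}z'\in Y$, then $\d_A(z,z')\le10\theta$ for every coset $A$. We say that $z\in G$ is \emph{close} to $A$ if $z^{-1}a\in Y$ for some $a\in P_A(z)$. Every element of $A$ is close to $A$.

The next lemma is a bottleneck property: the projection to $A$ can change only at points close to $A$.

\begin{lem}\label{neck}
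If $z^{-1}z'\in Y\cup H$ and neither $z$ nor $z'$ is close to $A$, then $P_A(z)=P_A(z')$.
\end{lem}

\begin{proof}
Suppose that $P_A(z)\ne P_A(z')$. Choose $a\in P_A(z)$ and $a'\in P_A(z')$. Let $B_1,\ldots,B_m$ be a list of large cosets for $(z,a)$, and let $\B$ be the set of these cosets. Define $\B'$ similarly for $(z',a')$. Both sets are non-empty since $z,z'$ are not close to $A$. Neither contains $A$, by Lemma \ref{proj} (a).

Let $B\in\B$. By Lemma \ref{proj} (b), $P_A(B)=P_A(z)\ne P_A(z')$. The same lemma now shows that $\d_B(z',c)\le2\theta$ for all $c\in A$. Taking $c=a'$, we see that $\B\cap\B'=\emptyset$. Taking $c=a$, we obtain
\begin{equation}\label{eqneck}
\d_B(z,a)\le\d_B(z,z')+2\theta,\qquad\text{and hence}\qquad \d_B(z,z')>4\theta.
\end{equation}
The analogous inequalities hold for $\B'$. If $z^{-1}z'\in H$, then Lemma \ref{proj} (a) and (\ref{eqneck}) give $\B=\B'=\{zH\}$, which contradicts disjointness. So $z^{-1}z'\in Y$.

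Since $\d_{B_m}(z,z')>3\theta$, Lemma \ref{order} gives $P_{B_j}(z')=P_{B_j}(a)$ for all $j<m$. Together with (\ref{eqneck}) for $B_m$, this yields $\nu(z,a)\le\nu_\B(z,z')+2\theta$. Similarly, $\nu(z',a')\le\nu_{\B'}(z,z')+2\theta$. As $\B$ and $\B'$ are disjoint,
$$
\nu(z,a)+\nu(z',a')\le\nu(z,z')+4\theta\le8\theta.
$$
Thus one of $z,z'$ is close to $A$, a contradiction.
\end{proof}

\begin{defn}
A \emph{chain} is a sequence $z_0,\ldots,z_m$ in $G$ such that $z_{k-1}^{-1}z_k\in Y\cup H$ for all $k$. Its $k$th step is an \emph{$H$-step} if $z_{k-1}^{-1}z_k\in H$, and is \emph{long} if $z_{k-1}^{-1}z_k\in H\setminus Y$. We say that such a step lies in the coset $z_kH$.
\end{defn}

\begin{lem}\label{Hsteps}
Suppose that the long steps of a chain $z_0,\ldots,z_m$ lie in pairwise distinct cosets. Then the sum of $\dhat(z_{k-1},z_k)$ over all $H$-steps is at most $\nu(z_0,z_m)+50\theta m$.
\end{lem}

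\begin{proof}
Let $I$ be the set of indices of long steps, and let $B_k=z_kH$ for $k\in I$. Put $\B_k=\{B_i\mid i\in I,\ i>k\}$ and $\sigma_k=\nu_{\B_k}(z_0,z_k)$, so that $\sigma_0=0$. We have $\nu_{\B_k}(z_{k-1},z_k)\le4\theta$ for all $k$. Indeed, for $k\notin I$ this follows from the definition of $Y$, and for $k\in I$ the left side vanishes because $B_k\notin\B_k$. By Lemma \ref{tri},
$$
\sigma_k\le\nu_{\B_k}(z_0,z_{k-1})+16\theta.
$$
Hence $\sigma_k\le\sigma_{k-1}+16\theta$ for all $k$, and $\sigma_k+\nu_{B_k}(z_0,z_{k-1})\le\sigma_{k-1}+16\theta$ for $k\in I$. In particular, all $\sigma_k$ are finite. Summing over $k$, and doing the same for the reversed chain, we get
$$
\sum_{k\in I}\nu_{B_k}(z_0,z_{k-1})\le16\theta m,\qquad \sum_{k\in I}\nu_{B_k}(z_k,z_m)\le16\theta m.
$$
For $k\in I$, the triangle inequality for $\d_{B_k}$ gives
$$
\dhat(z_{k-1},z_k)\le\nu_{B_k}(z_{k-1},z_0)+\nu_{B_k}(z_0,z_m)+\nu_{B_k}(z_m,z_k)+18\theta.
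$$
Every other $H$-step contributes at most $10\theta$. Adding these estimates proves the lemma.
\end{proof}

\begin{defn}
A pair $(z,z')$ \emph{detects} a coset $A$ if both $z$ and $z'$ are close to $A$ and $7\theta\le\d_A(z,z')\le27\theta$.
\end{defn}

\begin{lem}\label{detect}
Let $z_0,\ldots,z_m$ be a chain with no long step in $A$, and suppose that $\d_A(z_0,z_m)\ge27\theta$. Then there are $i<j$ such that $(z_i,z_j)$ detects $A$, $\d_A(z_0,z_i)\le10\theta$, and $\d_A(z_0,z_k)\le37\theta$ for all $k\le j$.
\end{lem}

\begin{proof}
We have $\d_A(z_{k-1},z_k)\le10\theta$ for all $k$. By Lemma \ref{neck}, $P_A$ is constant along any run of consecutive terms that are not close to $A$. Therefore, if no term strictly between $z_k$ and $z_l$ is close to $A$, then $\d_A(z_k,z_l)\le20\theta$. The bound improves to $10\theta$ if, in addition, one of $z_k,z_l$ is not close to $A$.

It follows that some terms are close to $A$. Let $z_i$ and $z_l$ be the first and the last of them. Then $\d_A(z_0,z_k)\le10\theta$ for $k\le i$, and $\d_A(z_l,z_m)\le10\theta$. Hence $\d_A(z_i,z_l)\ge7\theta$. Let $j>i$ be the least index such that $z_j$ is close to $A$ and $\d_A(z_i,z_j)\ge7\theta$. For $i<k\le j$, comparing $z_k$ with the last close term strictly before it gives $\d_A(z_i,z_k)\le7\theta+20\theta$. All claims follow.
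\end{proof}

We now make precise the observation from the introduction.

\begin{lem}\label{recover}
There are maps $\phi_1,\ldots,\phi_{60}\colon G\to Y$ with the following property. If $(z,z')$ detects a coset $A$, then $\nu(z,z')\le60\theta$ and $z\phi_k(z^{-1}z')\in P_A(z)$ for some $k$.
\end{lem}

\begin{proof}
Choose $a\in P_A(z)$ and $a'\in P_A(z')$ with $\nu(z,a),\nu(z',a')\le4\theta$. We have $\nu(a,a')=\nu_A(a,a')\le21\theta$. Applying Lemma \ref{tri} twice gives $\nu(z,z')\le53\theta$.

Let $s\in G$ satisfy $\nu(1,s)\le60\theta$. Each coset $B$ detected by $(1,s)$ has $\nu_B(1,s)\ge\theta$, so there are at most $60$ such cosets. Enumerate them, and for the $k$th one choose $\phi_k(s)\in P_B(1)\cap Y$. This is possible because $1$ is close to $B$. Set all remaining values of the maps $\phi_k$ equal to $1$. The required property holds since $(1,z^{-1}z')$ detects $z^{-1}A$.
\end{proof}

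\subsection{Programs}

Since $Y$ is countable, there is a map $\phi_0\colon G\to Y$ such that $Y=\{\phi_0^n(1)\mid n\ge0\}$. Let $\Phi=\{\phi_0,\ldots,\phi_{60}\}$. We work with words in the finite alphabet
$$
\Sigma=\{\,+\,,\ -\,,\ \ast\,,\ [\,,\ ]\,\}\sqcup\Omega\sqcup\Phi.
$$
The length of a word $u$ is denoted by $|u|$, and the length of the longest common prefix of $u$ and $v$ by $c(u,v)$.

\begin{defn}\label{progdef}
We define certain words, called \emph{programs}, and their \emph{values} by induction. The value of a program $u$ is denoted by $\bar u$. The empty word is a program with value $1$. Suppose that $n\ge1$ and that we are given
\begin{enumerate}
\item[--] programs $u_1,\ldots,u_n$, signs $\e_1,\ldots,\e_n\in\{+,-\}$, and a letter $\phi\in\Phi$;
\item[--] possibly empty words $U_1,\ldots,U_n$ in $\Omega$, representing $h_1,\ldots,h_n\in H$;
\item[--] integers $k_i$ with $0\le2k_i\le c(u_{i-1},u_i)$, for $2\le i\le n$.
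\end{enumerate}
For $i\ge 2$, let $u_i'$ be obtained from $u_i$ by deleting its first $2k_i$ letters. Then
\begin{equation}\label{prog}
v\;=\;u_1\,\e_1U_1\;{\ast}^{k_2}\,[\,u_2'\,]\,\e_2U_2\;\cdots\;{\ast}^{k_n}\,[\,u_n'\,]\,\e_nU_n\;\phi
\end{equation}
is a program, and its value is
$$
\bar v=\phi\big(\bar u_1^{\,\e_1}h_1\,\bar u_2^{\,\e_2}h_2\cdots\bar u_n^{\,\e_n}h_n\big).
$$
Here ${\ast}^k$ stands for $k$ copies of the letter $\ast$, and signs in exponents stand for $\pm1$.
\end{defn}

Two features of (\ref{prog}) are needed to obtain bounded valence: $v$ begins with $u_1$, and a prefix shared by consecutive programs is recorded at half its length. Because of the second feature, brackets in a program need not be balanced, so the next lemma requires an argument.

\begin{lem}\label{unique}
Every non-empty program can be written in the form (\ref{prog}) in exactly one way. Consequently, values are well defined. The set of all values is $Y$.
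\end{lem}

\begin{proof}
We prove uniqueness by induction on $|v|$, together with the following statement.
\begin{enumerate}
\item[($\dagger$)] If $u$ and $v$ are programs, then $u\,]$ is not a prefix of $v$.
\end{enumerate}
In (\ref{prog}), we have $|u_i|\le|u_{i-1}|+|u_i'|$ for $i\ge 2$, so every $u_i$ is shorter than $v$. Call the part of (\ref{prog}) after $u_1$, together with the data defining it, an \emph{instruction} for $u_1$. Every program is obtained from the empty word by appending instructions one after another.

Let $w$ be a program, and let $I,J$ be instructions for $w$ such that $wI$ and $wJ$ are both prefixes of a program $v$. We claim that $I$ and $J$ have the same data. Both have $u_1=w$. Suppose that their data agree up to and including $u_i$. The subsequent letters of $v$ determine $\e_i$ and $U_i$. If the next letter is in $\Phi$, both instructions end there. Otherwise we read off $k_{i+1}$ and an opening bracket. Let $u_{i+1}$ and $\tilde u_{i+1}$ be the next programs in $I$ and $J$. They have the same first $2k_{i+1}$ letters, and one of the words $u_{i+1}'\,]$ and $\tilde u_{i+1}'\,]$ is a prefix of the other. If the two programs were different, the shorter one followed by a closing bracket would be a prefix of the longer one. This is excluded by ($\dagger$) for programs shorter than $v$. The claim follows.

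By the claim, if a program $u$ is a prefix of $v$, then any sequence of instructions producing $u$ is an initial segment of any sequence producing $v$. For $u=v$, this is uniqueness. For $u\ne v$, it shows that the letter following $u$ in $v$ is a sign, which proves ($\dagger$).

All values lie in $Y$. Appending the two letters $+$ and $\phi_0$ to a program $u$ gives a program with value $\phi_0(\bar u)$. Hence every element of $Y$ is a value.
\end{proof}

\subsection{The induced action}

Let $H$ act on a connected graph $R$ with trivial vertex stabilizers, and fix a vertex $o\in R$. As in \cite[Section 3.3]{AHO}, we begin with the $G$-graph $G\times_HR$. It is a disjoint union of copies $R_A$ of $R$, one for each coset $A$, with $R_H=R$. We identify $x\in G$ with the vertex $xo\in R_{xH}$. Put
$$
M_0=4+160D\theta,\qquad M=4M_0,\qquad K=\max\{\d_R(1,h)\mid h\in H,\ \dhat(1,h)\le200\theta\}.
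$$
The maximum is over a finite set because $H\h(G,X)$. Fix an integer
$$
\lambda\ge\max\{2,K\}.
$$
Let $T$ be the rooted tree whose vertices are all words in $\Sigma$, where $u$ is adjacent to $u\sigma$ for every $\sigma\in\Sigma$.

\begin{defn}
The graph $S=S(\lambda)$ is obtained from $G\times_HR$ in two steps.
\begin{enumerate}
\item[1)] For every $x\in G$, attach a copy $T_x$ of $T$ by identifying its root with $x$. The vertices of $T_x$ are denoted by $(x,u)$.
\item[2)] For every $x\in G$ and every non-empty program $u$, join $(x,u)$ to $(x\bar u,u)$ by a new path of length $\lambda(|u|+M)$. We call this path a \emph{bridge} with program $u$.
\end{enumerate}
The group $G$ acts on $S$ in the natural way, with $g(x,u)=(gx,u)$.
\end{defn}

The graph $S$ is connected since every element of $X$ is a value. The group $G$ permutes the trees and the bridges freely. A vertex outside the copies of $R$ has valence at most $|\Sigma|+3$, and the valence of a vertex of $R_A$ increases by at most $|\Sigma|$. Thus vertex stabilizers are trivial and part (b) of Theorem \ref{main3} holds.

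A path is \emph{bridge-free} if it contains no edge of a bridge. The following property is immediate from the construction.
\begin{enumerate}
\item[({\bf P})] Let $r$ be a bridge-free path from $(x,u)$ to $(x',u')$. Then $x^{-1}x'\in H$ and
$$
\ell(r)\ge|u|+|u'|-2c(u,u')\ge|u|-|u'|.
$$
If $x\ne x'$, then $r$ passes through the vertices $x$ and $x'$ of $R_{xH}$.
\end{enumerate}
A geodesic that begins and ends with a bridge has the form $e_1r_1e_2\cdots r_{n-1}e_n$, where the $e_i$ are bridges and the $r_i$ are bridge-free. If $e_i$ goes from $T_{x_i}$ to $T_{x_i'}$, then $x_1,x_1',\ldots,x_n,x_n'$ is a chain. We call it the \emph{chain of the geodesic}. By ({\bf P}), it can have a long step in a coset $A$ only if the corresponding path $r_i$ meets $R_A$.

\section{Proofs of the main results}

\subsection{Convexity and shortcuts}

For every $x\in G$, choose $\pi(x)\in P_H(x)$. Then $\pi$ is the identity on $H$, and
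\begin{equation}\label{lip}
\d_H(x,y)\le200\theta\quad\Longrightarrow\quad\d_R(\pi(x),\pi(y))\le K.
\end{equation}
Convexity follows from the Lipschitz retraction argument of \cite[Section 4.2]{AHO}.

\begin{lem}\label{convex}
Every $R_A$ is convex in $S$.
\end{lem}

\begin{proof}
It suffices to consider $R$. If it is not convex, there is a non-trivial geodesic $p$ that meets $R$ only at its endpoints. These are elements $h,h'\in H$. Since $T_h$ is a tree, $p$ crosses $n\ge1$ bridges. The chain of the part of $p$ from the first bridge to the last one goes from $h$ to $h'$. It has $2n-1$ steps and no long step in $H$. Applying (\ref{lip}) to each step, we obtain
$$
\d_R(h,h')\le2Kn<\lambda Mn\le\ell(p),
$$
a contradiction.
\end{proof}

The next proposition is the main step. It is essential that its inequality has no multiplicative constant.

\begin{prop}\label{short}
Suppose that $(z,z')$ detects a coset $A$. Let $p$ be a geodesic in $S$ starting at a vertex $w\in T_z$, where either $w=z$ or $p$ begins with a bridge. Suppose that $p$ visits $T_{z'}$ and crosses a bridge afterwards. Then $\d_S(w,a)\le\ell(p)$ for some $a\in P_A(z)$.
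\end{prop}

\begin{proof}
Write $p=qq'$, where $q$ ends at a vertex of $T_{z'}$ and $q'$ crosses a bridge. We have $z\ne z'$ since $\d_A(z,z')>\theta$. Let $n_0$ be the number of bridges in $q$. If $n_0=0$, then $w=z$ and $zH=z'H$. In this case $zH=A$ by Lemma \ref{proj} (a), and we take $a=z$. Assume from now on that $n_0\ge1$.

Write $q=e_1r_1\cdots e_nr_n$, where the $r_i$ are bridge-free and $e_i$ is a bridge from $(x_i,u_i)$ to $(x_i',u_i)$. There is one exception: if $q$ does not begin with a bridge, then $e_1$ is the trivial path at $w=z$, the program $u_1$ is empty, and $x_1=x_1'=z$. In either case, $w=(z,u_1)$ and $n\le n_0+1\le2n_0$. Put $x_{n+1}=z'$ and $h_i=(x_i')^{-1}x_{i+1}\in H$. For suitable signs $\e_i$, we have
$$
z^{-1}z'=\bar u_1^{\,\e_1}h_1\cdots\bar u_n^{\,\e_n}h_n.
$$

{\it Step 1: a program for the projection.} Consider the chain $x_1,x_1',\ldots,x_n,x_n',x_{n+1}$, which has $2n$ steps. If two of its long steps were in the same coset $B$, then $q$ would leave $R_B$ and return to it, contrary to Lemma \ref{convex}. Hence Lemmas \ref{Hsteps} and \ref{recover} give
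$$
\sum_{i=1}^n\dhat(1,h_i)\le60\theta+100\theta n\le160\theta n.
$$
By Lemma \ref{DGO} (b), the $h_i$ are represented by words $U_i$ in $\Omega$ of total length at most $160D\theta n$. By Lemma \ref{recover}, there is $\phi\in\Phi$ such that $a=z\phi(z^{-1}z')\in P_A(z)$.

Let $v$ be the program (\ref{prog}) defined by these data and $k_i=\lfloor c(u_{i-1},u_i)/2\rfloor$. Then $z\bar v=a$. Put
$$
L=\sum_{i=1}^n|u_i|,\qquad J=\sum_{i=2}^nc(u_{i-1},u_i).
$$
Counting the letters in (\ref{prog}), we find
$$
|v|=L-\sum_{i=2}^nk_i+\sum_{i=1}^n|U_i|+3n-1\le L-J/2+M_0n.
$$

{\it Step 2: the shortcut.} Since $u_1$ is a prefix of $v$, we can go from $w$ up to $(z,v)$, cross the bridge to $(a,v)$, and descend to $a$. Using $\lambda\ge2$, we obtain
\begin{align}
\d_S(w,a)&\le(|v|-|u_1|)+\lambda(|v|+M)+|v|\notag\\
&\le(\lambda+2)L-2J-|u_1|+2\lambda M_0n+\lambda M.\label{upper}
\end{align}

{\it Step 3: the length of $p$.} The paths $e_1,\ldots,e_n$ have total length $\lambda L+\lambda Mn_0$. By ({\bf P}), the paths $r_1,\ldots,r_{n-1}$ have total length at least $2L-|u_1|-|u_n|-2J$. Let $u$ be the program of the first bridge of $q'$. Again by ({\bf P}), the part of $p$ from the end of $e_n$ to the end of this bridge has length at least
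$$
|u_n|-|u|+\lambda(|u|+M)\ge|u_n|+\lambda M.
$$
Therefore
\begin{equation}\label{lower}
\ell(p)\ge(\lambda+2)L-2J-|u_1|+\lambda Mn_0+\lambda M.
\end{equation}
Since $Mn_0=4M_0n_0\ge2M_0n$, the proposition follows from (\ref{upper}) and (\ref{lower}).
\end{proof}

\subsection{Strong contraction}

\begin{prop}\label{bgi}
Let $p$ be a geodesic in $S$ that is disjoint from $R$ and begins and ends with a bridge. If $z_0,\ldots,z_m$ is its chain, then $\d_H(z_0,z_m)\le130\theta$.
\end{prop}

\begin{proof}
The chain has no long step in $H$, so $\d_H(z_{k-1},z_k)\le10\theta$ for all $k$. Suppose that $p$ is a counterexample with the least number of bridges. It has more than one bridge, and deleting the last two steps shows that
$$
130\theta<\d_H(z_0,z_m)\le150\theta.
$$
Apply Lemma \ref{detect} to the chain and to its reverse. We obtain indices $i<j$ and $j'<i'$ such that $(z_i,z_j)$ and $(z_{i'},z_{j'})$ detect $H$. Moreover, $\d_H(z_i,z_{i'})\le170\theta$ and
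$$
\d_H(z_0,z_k)\le37\theta\ \text{ for }k\le j,\qquad \d_H(z_k,z_m)\le37\theta\ \text{ for }k\ge j'.
$$
It follows that $j<j'$ and $\d_H(z_j,z_{j'})>56\theta$. Hence $j'-j\ge6$. Every other step of the chain comes from a bridge, so $p$ crosses at least three bridges between the vertices corresponding to $z_j$ and $z_{j'}$. Let $e$ and $e'$ be the first and the last of them.

We next choose a vertex $w\in T_{z_i}$ on $p$. If $z_i$ corresponds to the origin of a bridge, let $w$ be this origin. If it corresponds to the end of a bridge and $z_{i+1}=z_i$, let $w$ be the origin of the next bridge. In the remaining case, $p$ passes through the root $z_i$ before the next bridge by ({\bf P}), and we let $w=z_i$. Choose $w'\in T_{z_{i'}}$ in the same way for the reverse of $p$.

The part of $p$ from $w$ to $w'$ is a concatenation $p_1p_2p_3$, where $p_1$ ends with $e$ and $p_3$ begins with $e'$. Proposition \ref{short} applies to $p_1$ and to the reverse of $p_3$. It gives $a\in P_H(z_i)$ and $a'\in P_H(z_{i'})$ with $\d_S(w,a)\le\ell(p_1)$ and $\d_S(a',w')\le\ell(p_3)$. Since $\dhat(a,a')\le170\theta$ and $p_2$ contains a bridge, we have
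$$
\d_S(a,a')\le K<\lambda M\le\ell(p_2).
$$
Thus $\d_S(w,w')<\ell(p_1p_2p_3)$, which is impossible as $p$ is a geodesic.
\end{proof}

\begin{cor}\label{contr}
The subgraph $R$ is strongly contracting in $S$.
\end{cor}

\begin{proof}
Call $x\in G$ a \emph{label} of a point $s\in S\setminus R$ if $s\in T_x\cup R_{xH}$, or if $s$ is an interior point of a bridge with an end in $T_x$. Every $s\in S\setminus R$ has a label. Two labels $x,y$ of the same point differ by an element of $Y$ or lie in a common coset other than $H$, so $\d_H(x,y)\le10\theta$.

Consider a geodesic disjoint from $R$ that contains no entire bridge. Its endpoints have labels that are equal or lie in a common coset other than $H$. Hence $\d_H(x,y)\le21\theta$ for arbitrary labels $x,y$ of its endpoints. Any other geodesic disjoint from $R$ consists of two such pieces and a piece covered by Proposition \ref{bgi}. As $21+130+21\le200$, we deduce the following from (\ref{lip}).
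\begin{enumerate}
\item[($\ddagger$)] If $x,y$ are labels of the endpoints of a geodesic disjoint from $R$, then $\d_R(\pi(x),\pi(y))\le K$.
\end{enumerate}

Let $s\notin R$ have a label $x$, and let $s^*$ be a point of $R$ nearest to $s$. A geodesic $[s,s^*]$ meets $R$ only at $s^*$. Therefore $s^*\in H$, and the points of this geodesic just before $s^*$ lie in $T_{s^*}$ and have label $s^*$. By ($\ddagger$), we have $\d_R(\pi(x),s^*)\le K$.

Now let $\d_S(s,t)\le\d_S(s,R)$, and let $s^*,t^*$ be nearest points of $R$. If $s\in R$, then $s^*=t^*$. If $s\notin R$ and $t\in R$, then $t^*=t$ is also nearest to $s$, so $\d_S(s^*,t^*)\le2K$. Otherwise, a geodesic $[s,t]$ is disjoint from $R$. Then ($\ddagger$) and the previous paragraph give $\d_S(s^*,t^*)\le3K$.
\end{proof}

\subsection{Statistical convex-cocompactness}

So far, $\lambda$ has been any integer not less than $\max\{2,K\}$. The alphabet $\Sigma$, the programs, and the constants $M$ and $K$ do not depend on it.

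\begin{prop}\label{scc}
Suppose that $H$ is infinite, $H\ne G$, and $R$ is the Cayley graph of $H$ with respect to a finite generating set. Then the action of $G$ on $S(\lambda)$ is statistically convex-cocompact for all sufficiently large $\lambda$.
\end{prop}

\begin{proof}
The orbit $Go$ consists of all vertices of the graphs $R_A$. We first bound $\omega(\mathcal O_{1,1})$ from above. Let $g\in\mathcal O_{1,1}$ satisfy $2<\d_S(1,g)\le r$, and let $p$ be a geodesic as in the definition of $\mathcal O_{1,1}$. It is non-trivial, and its endpoints are at distance exactly $1$ from $Go$. Thus they are neighbors of the roots in $T_1$ and $T_g$. Adding two edges to $p$, we obtain a path from $1$ to $g$ without backtracking, of length at most $r+4$, that consists of tree edges and entire bridges.

If the bridges have programs $u_1,\ldots,u_n$, then $\lambda\sum(|u_i|+1)\le r+4$, and the path has at most $2\sum|u_i|$ tree edges. So it is determined by at most $2(r+4)/\lambda$ moves, each along a tree edge or across a bridge. There are at most $|\Sigma|+3$ choices for each move. Hence
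\begin{equation}\label{gap}
\omega(\mathcal O_{1,1})\le\frac{2\log(|\Sigma|+3)}{\lambda}.
\end{equation}

We now bound $\omega(G)$ from below. Choose $y\in X\setminus H$ and a program $u$ with value $y$. Then $\d_S(1,y)\le\lambda\kappa$, where $\kappa=2|u|+M$. Fix an integer $N$ such that
\begin{equation}\label{N}
\log N>2(\kappa+1)\log(|\Sigma|+3).
\end{equation}
Since $H$ is infinite and $\dhat$-balls are finite, there are $h_1,\ldots,h_N\in H$ such that $1,h_1,\ldots,h_N$ are pairwise more than $2\theta$ apart with respect to $\dhat$. By Lemma \ref{proj} (a), the sets
$$
V_i=\{z\in G\mid h_i\in P_H(z)\}
$$
are pairwise disjoint. They are non-empty as $h_i\in V_i$.

If $z\in V_j$, then $yh_j\in P_{yH}(yz)$ and $y\in P_{yH}(1)$, so $\d_{yH}(yz,1)>2\theta$. By Lemma \ref{proj} (b), $P_H(yz)=P_H(yH)$, and this set contains $1$. Thus $h_iyV_j\subseteq V_i$ for all $i,j$. It follows that the $N^k$ products $h_{i_1}y\cdots h_{i_k}y$ are pairwise distinct for every $k$. If $\lambda\ge\max_i\d_R(1,h_i)$, they are all within $k\lambda(\kappa+1)$ of $1$. Therefore
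$$
\omega(G)\ge\frac{\log N}{\lambda(\kappa+1)}>\omega(\mathcal O_{1,1})
$$
by (\ref{gap}) and (\ref{N}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Let $S=S(\lambda)$ with $\lambda$ sufficiently large. Part (a) follows from Lemma \ref{convex} and Corollary \ref{contr}. Part (b) was verified in Section 3.3, and part (c) is Proposition \ref{scc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Clearly (c) implies (b), and (b) implies (a) by Proposition \ref{known}. Assume (a). By Proposition \ref{known} (a), $g$ lies in an infinite virtually cyclic hyperbolically embedded subgroup $H$. We have $H\ne G$ since $G$ is not virtually cyclic.

Apply Theorem \ref{main3} to the Cayley graph $R$ of $H$ with respect to a finite generating set. We get a free, statistically convex-cocompact action of $G$ on a connected graph $S$ of bounded valence. Since $R$ is convex and $\langle g\rangle$ has finite index in $H$, the map $n\mapsto g^no$ is a quasi-isometric embedding. Its image is at finite Hausdorff distance from $R$ and is therefore strongly contracting.
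\end{proof}

\subsection{An obstruction to cocompactness}

In this section, $G$ is the group from Theorem \ref{main2}, $|\cdot|$ is the word length with respect to $\{a,b,t,x\}$, and $\d$ is the corresponding metric. The example rests on the fact that conjugation by $t$ has logarithmic growth. Automorphisms with such growth were obtained from distorted elements, by a different construction, in \cite{CouAut}.

Let $B=\langle a,b\mid b^{-1}ab=a^2\rangle$ and $Q=B\times\langle t\rangle$. The last relation of $G$ is equivalent to $x^{-1}tx=ta^{-1}$. Thus $G$ is an HNN-extension of $Q$ with associated subgroups $\langle t\rangle$ and $\langle ta^{-1}\rangle$.

\begin{lem}\label{almost}
For every $g\in G\setminus\{1\}$, there is a sequence $(f_n)$ in $G$ such that
$$
\d(f_n,\langle g\rangle)\to\infty\qquad\text{and}\qquad\frac{\d(f_n,gf_n)}{\d(f_n,\langle g\rangle)}\to0.
$$
\end{lem}

\begin{proof}
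{\it Case 1.} Suppose that $g$ is conjugate to some $g_0\in Q$. If $g_0\in\langle t\rangle$, then it commutes with $a$ and $\langle g_0\rangle\cap\langle a\rangle=\{1\}$. Otherwise it commutes with $t$, and $\langle g_0\rangle\cap\langle t\rangle=\{1\}$ because $B$ is torsion free. So $g$ commutes with an element $f$ of infinite order such that $\langle f\rangle\cap\langle g\rangle=\{1\}$. Let $f_n=f^n$. The cosets $\langle g\rangle f_n$ are pairwise distinct, whence $\d(f_n,\langle g\rangle)\to\infty$, while $\d(f_n,gf_n)=|g|$.

{\it Case 2.} Suppose that $g$ is hyperbolic on the Bass--Serre tree, and let $f_n=t^n$. We have $t^{-n}xt^n=xa^n$, and $|a^n|=O(\log n)$ by the relation $b^{-1}ab=a^2$. Since $t$ commutes with the other generators, $\d(f_n,gf_n)=|t^{-n}gt^n|=O(\log n)$.

Each generator moves the vertex stabilized by $Q$ a distance at most $1$, and $g^{-k}t^n$ moves it a distance at least $|k|$. Hence $|g^{-k}t^n|\ge|k|$. Let $\chi\colon G\to\mathbb Z$ be the homomorphism sending $t$ to $1$ and $a,b,x$ to $0$. It gives $|g^{-k}t^n|\ge n-|k|\,|\chi(g)|$. Combining the two inequalities, we obtain $\d(f_n,\langle g\rangle)\ge n/(1+|\chi(g)|)$.
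\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By \cite[Corollary 2.3]{MO}, an HNN-extension is acylindrically hyperbolic if both associated subgroups are proper in the base group and one of them has finite intersection with some conjugate of itself. This applies to $G$, since $\langle t\rangle\cap x^{-1}\langle t\rangle x=\{1\}$.

Let $G$ act on a geodesic space $S$ with quasi-isometrically embedded orbits. Suppose that $g$ is weakly contracting. Let $Z=\langle g\rangle o$, and let $\pi\colon S\to Z$, $\alpha$, and $C$ be as in Section 2.1. The translation length $\tau=\lim_k\d_S(o,g^ko)/k$ is positive. Fix an integer $j>C/\tau$.

By Lemma \ref{almost}, the point $s=f_no$ satisfies $j\,\d_S(s,gs)\le\alpha\,\d_S(s,Z)$ for some $n$. The points $s_i=g^{ij}s$ are all at the same distance from $Z$, and $\d_S(s_i,s_{i+1})\le\alpha\,\d_S(s_i,Z)$. Therefore $\d_S(\pi(s_0),\pi(s_k))\le kC$ for all $k\ge1$. Since $\d_S(s_i,\pi(s_i))$ is bounded independently of $i$, we conclude that
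$$
j\tau=\lim_{k\to\infty}\frac{\d_S(s_0,s_k)}{k}\le C,
$$
contrary to the choice of $j$. The last claim of the theorem follows from the \v Svarc--Milnor Lemma.
\end{proof}

The graph in Theorem \ref{main1} depends on the element $g$. We do not know the answers to the following.

\begin{prob}
Let a countable group $G$ act acylindrically on a hyperbolic space. Is there a single proper action of $G$ on a proper geodesic space in which all loxodromic elements of the given action are strongly contracting?
\end{prob}

\begin{prob}
Suppose that a generalized loxodromic element of a finitely generated group is weakly contracting in a Cayley graph. Is it strongly contracting for some proper cobounded action on a geodesic space?
\end{prob}

\end{document}
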